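\documentclass[11pt]{amsart}

\usepackage{amsfonts, amssymb, amsmath, mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[left=25mm,right=25mm,top=38mm,bottom=34mm]{geometry}
\usepackage[utf8]{inputenc}

\newcommand{\spa}{\medskip}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
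\newcommand{\End}{\mathrm{End}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\sep}{\mathrm{sep}}

\newtheorem{theo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{coro}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}
\newtheorem{exam}[subsection]{Example}
\newtheorem{nota}[subsection]{Notation}
\newtheorem{cons}[subsection]{Construction}
\numberwithin{equation}{section}

\begin{document}

\title{Integral parabolicity and the reduction of congruence covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how $p$ decomposes in the $p$-power congruence covers attached to an arbitrary smooth projective family over a number field. For all but finitely many $p$, the decomposition group of the Gauss valuation is the group of $\Zp$-points of a parabolic subgroup of the monodromy group, up to a bounded correction which disappears in the simply connected case. The inertia group is its unipotent radical. This extends the description of modular curves at $p$, due to Igusa and Katz--Mazur, to every family, and gives an integral counterpart of Crew's parabolicity conjecture in mixed characteristic. No ordinarity is assumed. The proof rests on an analogue of $\dagger$-hulls modulo $p$ and on Stepanov's method.
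\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $f\colon Y\to X$ be a smooth projective morphism over a number field $E\subseteq\C$, with $X$ smooth and geometrically connected. Fix $n\geq 0$, let $\Lambda$ be a fibre of $R^nf_*\Z$ modulo torsion, and let $\bG\subseteq\GL(\Lambda)$ be the Zariski closure of the monodromy. We assume that $\bG_\Q$ is connected, which can be arranged by a finite étale cover of $X$. It is then semisimple \cite{Del71}.

For a prime $p$, write $k=\bar{\F}_p$, $W=W(k)$, and $K=W[\tfrac1p]$, and choose an embedding $v\colon\bar{\Q}\hookrightarrow\bar K$. If $p$ is large, a fixed model of $X$ has a smooth connected special fibre $X_k$ at $v$, whose generic point defines the \textit{Gauss valuation} of $\bar K(X)$. We denote by
$$I_v\subseteq D_v\subseteq \bG(\Zp)$$
the images of its inertia and decomposition groups under the monodromy representation on $\Lambda\otimes\Zp$. These groups govern the reduction of the covers $X(p^j)\to X_{\bar K}$ which trivialise $\Lambda/p^j$. For the universal elliptic curve, $D_v$ is a Borel subgroup of $\mathrm{SL}_2(\Zp)$ and $I_v$ is its unipotent radical \cite{Igu68}, \cite[Ch. 13]{KM85}. We prove that every family behaves in this way.

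If $P$ is a parabolic or Levi subgroup of a semisimple group, we write $\tilde P$ for its inverse image in the simply connected cover and $P(\Zp)^+\subseteq P(\Zp)$ for the image of $\tilde P(\Zp)$. For $p$ large, this is a normal subgroup whose index is at most the degree of the cover.

\begin{theo}[Theorem \ref{main:t}]\label{intro-main:t}
For all but finitely many $p$ and every $v$, there is a parabolic subgroup $\bP\subseteq\bG_{\Zp}$, with unipotent radical $\bN$, such that
$$\bP(\Zp)^+\subseteq D_v\subseteq\bP(\Zp)\qquad\text{and}\qquad I_v=\bN(\Zp).$$
\end{theo}

The type of $\bP$ is explicit. The simple roots of its Levi quotient $\bM$ are those whose whole Frobenius orbit is orthogonal to the Hodge cocharacter (Definition \ref{P:d}). In particular, the type may vary with $p$, as in Example \ref{unitary:e}. In geometric terms we obtain the following.

\begin{coro}[Corollary \ref{covers:c}]\label{intro-covers:c}
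Suppose that $\bG_\Q$ is simply connected. For all but finitely many $p$ and all $j\geq1$, the irreducible components of the special fibre of the normalisation of $X_{\calO_{\bar K}}$ in $X(p^j)$ are indexed by $(\bG/\bP)(\Z/p^j)$. Each of them is generically a purely inseparable cover, of degree $p^{j\dim\bN}$, of a connected Galois cover of $X_k$ with group $\bM(\Z/p^j)$.
\end{coro}

Our starting point is \textit{Crew's parabolicity conjecture} \cite{Cre92}, proved by D'Addezio \cite{DA23} following work of Tsuzuki \cite{Tsu23}. For an overconvergent $F$-isocrystal with constant Newton polygon, it identifies the convergent monodromy group with the stabiliser of the slope filtration in the overconvergent one. This is a statement about algebraic groups over a $p$-adic field. It gives the Zariski closure of the Galois representation attached to the graded pieces, but it does not control the image modulo $p$. For Theorem \ref{intro-main:t} we need the image itself.

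\begin{theo}[Proposition \ref{generic:p} and Theorem \ref{Igusa:t}]\label{intro-Igusa:t}
For all but finitely many $p$ and every $v$, the crystalline cohomology of the reduction of $f$ is generically $\mu$-ordinary for its monodromy group. The image $\Gamma_v$ of the associated Igusa representation satisfies $M(\Zp)^+\subseteq\Gamma_v\subseteq M(\Zp)$.
\end{theo}

The terms are defined in \S\ref{sec:crystals}, and the group $M$ turns out to be isomorphic to $\bM$. At an ordinary prime, the Igusa representation is the sum of the unit-root representations attached to the graded pieces of the slope filtration.

\spa

Results of this kind have been proved for special families. For Shimura varieties, see \cite{Wed99} for the density of the $\mu$-ordinary locus and \cite{Igu68, FC90, Hid11, vHX21, KS21} for the irreducibility of Igusa towers; the proof in \cite{vHX21} uses the parabolicity theorem. The moduli space of curves is treated in \cite{AP08}. These arguments use Hecke symmetries, versal deformations, or explicit degenerations, none of which is available in general. Farb--Kisin--Wolfson \cite{FKW21} study the ramification at $p$ of congruence covers for ordinary abelian schemes by Serre--Tate theory. For one-parameter families, Zhu \cite{Zhu26} recently proved generic ordinarity for a hyperelliptic pencil proposed by Katz, and Caruso--Fürnsinn--Vargas-Montoya \cite{CFV25} conjecture that the Galois groups of reductions of $D$-finite series vary uniformly with $p$.

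\spa

We treat separately the three layers of $\bP$. For the derived group of $\bM$ we prove a version modulo $p$ of the theorem on $\dagger$-hulls of \cite{Tsu23, DA23} (Theorem \ref{hull:t}). In \cite{DA25}, D'Addezio shows that a special case of that theorem follows from a boundedness argument of Tate, once the crystal is extended logarithmically over the boundary. We also argue by boundedness, but in the direction of varying $p$. The height $h$ of a hull satisfies $h=O(h/p+1)$, and a horizontal subbundle of bounded height has to be stable under the monodromy group in characteristic $0$. The use of Frobenius to divide degrees by $p$ is familiar from the theory of Higgs--de Rham flows \cite{LSZ19}.

For the abelianisation of $\bM$ we follow Igusa and compute the local monodromy at a simple zero of a Hasse invariant. In higher rank the differential equation no longer forces the zeros to be simple, and we produce a suitable one with auxiliary polynomials in the manner of Stepanov \cite{Ste69}. Finally, we recover $\bN$ from Faltings' relative Fontaine--Laffaille theory \cite{Fal89}. We do not make the finite set of excluded primes explicit, and we claim nothing at those primes.

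\subsection*{Overview of the paper}
The parabolic subgroup and the Igusa representation are constructed on the crystalline side in \S\ref{sec:crystals}. Section \ref{sec:heights} contains the estimates on horizontal subspaces. They are applied to $\dagger$-hulls in \S\ref{sec:hull} and to Hasse invariants in \S\ref{sec:local}, where Theorem \ref{intro-Igusa:t} is completed. In \S\ref{sec:main} we pass to étale cohomology and prove Theorem \ref{intro-main:t}.

\section{Crystals with monodromy structure}\label{sec:crystals}
The aim of this section is to reduce the structure group of the Gauss--Manin connection, together with its Frobenius, to the monodromy group (Proposition \ref{Frob:p}). We then define the $\mu$-ordinary locus and the Igusa representation (Construction \ref{rho:c}).

\subsection{} We freely replace $E$ by a finite extension. Objects over $E$ are spread out over a ring of $S$-integers and base changed to $W$ or $k$ along $v$, without change of notation. \textit{From now on $p$ is large.} Both the lower bound on $p$ and the constants implied by $O(\cdot)$ depend only on data fixed in characteristic $0$. We use finitely many representations of finitely many split reductive groups, so irreducibility and direct sum decompositions persist modulo $p$. We may assume $\bG\neq1$.

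Let $(H,\nabla,\mathrm{Fil})$ be the $n$-th relative de Rham cohomology of $f$. Choose a smooth connected curve $C\to X$ whose monodromy is Zariski dense in $\bG$. After passing to a finite cover, $Y_C$ has a semistable model over the smooth compactification $\bar C$ \cite{KKMS73}. Its log de Rham cohomology is the canonical extension of $H|_C$, which we still call $H$.

Fix $x_0\in C(E)$ and put $V=H_{x_0}$. Let $G\subseteq \GL(V)$ be the subgroup fixing all horizontal tensors of $H$. Since $\nabla$ is regular and $\bG_\Q$ is reductive, we have $G_\C\simeq\bG_\C$, and the horizontal tensors over $X$, $C$, and $\bar C$ are the same. Choose a finite sum $\calT$ of bundles $H^{\otimes a}\otimes (H^\vee)^{\otimes b}$ such that $G$ is the pointwise stabiliser of the space $\calS$ of horizontal sections of $\calT$. A \textit{frame} is a local isomorphism $V\otimes\calO\simeq H$ which respects every element of $\calS$. It is \textit{adapted} if it also respects the Hodge filtrations.

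\begin{lemm}\label{frames:l}
The Hodge filtration of $V$ is split by a cocharacter $\mu$ of $\GL(V)$ which normalises $G$. Its stabiliser $Q\subseteq G$ is parabolic, and the adapted frames form a $Q$-torsor over $X$ and over $\bar C$.
\end{lemm}
\begin{proof}
The assertions can be checked over $\C$. For $x$ in the universal cover of $X(\C)$, let $\mu_x$ be the Hodge cocharacter, transported horizontally to $x_0$. By the theorem of the fixed part \cite{Del71}, $\mu_x$ preserves the $G$-invariants of every tensor space and acts on them independently of $x$. Hence $\mu_x$ normalises $G$ and $\mu_x(z)\mu_{x_0}(z)^{-1}\in G$. The $\mu_x$ thus form a continuous family of cocharacters of $G\cdot\mu_{x_0}(\mathbb G_m)$, so they are conjugate under $G$. This proves the lemma over $X$.

The canonical extension is an exact tensor functor on connections with unipotent local monodromy, so the frames form a $G$-torsor over $\bar C$. Its reduction to $Q$ extends because $G/Q$ is proper.
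\end{proof}

\begin{nota}\label{reps:n}
Choose a maximal torus $T\subseteq G$ centralised by $\mu$ and a Borel subgroup $B\supseteq T$ such that $\ell(\alpha)\coloneqq-\langle\alpha,\mu\rangle\geq0$ for all $\alpha$ in the set $\Delta$ of simple roots. Then $Q$ contains the opposite Borel subgroup $B^-$.

For a dominant weight $\lambda$ of the simply connected cover $\tilde G$, let $V_\lambda$ be the irreducible representation with highest weight vector $v_\lambda$, and let $\omega_\lambda\in V_\lambda^\vee$ be the coordinate along $v_\lambda$. When $\lambda$ is the fundamental weight $\varpi_\alpha$, we write $V_\alpha$, $v_\alpha$, and $\omega_\alpha$. We grade $V_\lambda=\bigoplus_{j\geq0}V_\lambda^j$ by placing the weight $\lambda-\sum n_\alpha\alpha$ in degree $\sum n_\alpha\ell(\alpha)$. Let $p^\mu$ act on $V^j_\lambda$ by $p^j$. Modulo $p$, this operator is the projection $\pi$ onto $V_\lambda^0$. Note that $Q$ preserves $\ker\pi$, and that $V_\alpha^0$ is spanned by $v_\alpha$ if $\ell(\alpha)>0$.
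\end{nota}

\subsection{}\label{FL:s} By \cite[Thm. 6.2]{Fal89}, $H$ is a Fontaine--Laffaille module over the $p$-adic completion of $X_W$, and a logarithmic one over that of $\bar C_W$. We use this in the following form. A \textit{test ring} is the $p$-adic completion $A$ of an affine étale chart or a local ring of $X_W$ or $\bar C_W$, or of the ring $W[[t]]$ or $W((t))$ at a point of $C$. It comes with a Frobenius lift $\sigma$, logarithmic at the cusps. The module $H_A$ has a horizontal $\sigma$-linear endomorphism $\varphi$, and in an adapted frame the matrix of $\varphi\circ\mu(p)^{-1}$ is invertible over $A$. A change of $\sigma$ modifies $\varphi$ by the Taylor isomorphism, which respects horizontal tensors and is the identity modulo $p$.

\begin{prop}\label{Frob:p}
There is a $\Zp$-form $V_0$ of $V_W$, with Frobenius $\sigma$, such that $G$, $B$, and $T$ are defined over $\Zp$ and, in every adapted frame over a test ring $A$,
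$$\varphi=g\circ\sigma\circ\mu(p)\quad\text{with}\quad g\in G(A).$$
\end{prop}
\begin{proof}
If $s\in\calS_K$, the sections $\varphi(s)$ for the various local Frobenius lifts glue to a horizontal section of $\calT[\tfrac1p]$. Over $\bar C$ this section is algebraic by formal GAGA, so it equals some $\Phi(s)\in\calS_K$. The same equality holds over $X$, since a horizontal section is determined by its value at $x_0$.

It follows that the Frobenius of the fibre at $x_0$ normalises $G$. Write it as $\tau\circ\mu(p)$, where $\tau$ is a semilinear bijection of $V_W$. Then $\tau$ normalises $G_W$, and after multiplying it by an element of $G(W)$ we get a bijection $\sigma$ which also preserves $B$ and $T$. Let $V_0$ be its module of fixed vectors. In an adapted frame, $\varphi=g\sigma\mu(p)$ with $g\in\GL(V)(A)$. Both $\varphi$ and $\sigma\mu(p)$ act on $\calS_K$ as $\Phi$, so $g\in G(A)$.
\end{proof}

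The Frobenius $\sigma$ permutes $\Delta$ and induces semilinear bijections $V_\lambda\to V_{\sigma\lambda}$ with $v_\lambda\mapsto v_{\sigma\lambda}$. If $\lambda$ is in the root lattice, or if $g$ has been lifted to $\tilde G(A)$, we put
$$\varphi\coloneqq g\circ\sigma\circ p^\mu\colon V_\lambda\otimes A\to V_{\sigma\lambda}\otimes A.$$
A change of frame by $q\in Q(A)$ replaces $g$ with $q^{-1}g\,\sigma(\mu(p)q\mu(p)^{-1})$. Hence, for $\lambda$ in the root lattice, $\varphi$ is a well-defined map between the vector bundles associated with $V_\lambda$ and $V_{\sigma\lambda}$. Modulo $p$ it does not depend on the Frobenius lift, so it is defined over all of $X_k$ and $\bar C_k$.

In an adapted frame we have $\nabla=d+\Theta$, where $\Theta$ is a form with values in $\mathfrak g=\Lie(G)$. The horizontality of $\varphi$ reads
\begin{equation}\label{horizontal:eq}
dg+\Theta g=g\cdot\sigma^*\big(\mu(p)\Theta\mu(p)^{-1}\big).
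\end{equation}

\begin{lemm}\label{horizontal:l}
Let $A$ be a test ring over $C$ with a coordinate $t$ such that $\sigma(t)=t^p$. For $w\in V_\lambda\otimes A/p$, the vector $\nabla(g\sigma(w))$ is divisible by $t^{p-1}$, and it vanishes if $w\in V^0_\lambda\otimes A/p$. In particular, the values of $\varphi$ are horizontal modulo $p$.
\end{lemm}
\begin{proof}
Write $\Theta=\theta\,dt$. By Griffiths transversality, the $\mu$-weights of $\theta$ are at least $-1$. Thus the right-hand side of \eqref{horizontal:eq} is congruent to $g\,\sigma(\theta_{-1})t^{p-1}dt$, where $\theta_{-1}$ is the component of weight $-1$. This component kills $V^0_\lambda$.
\end{proof}

\begin{defi}\label{P:d}
Let $\Delta_M$ be the set of $\alpha\in\Delta$ such that $\ell(\sigma^i\alpha)=0$ for all $i$, and let $P=MN\supseteq B$ be the corresponding parabolic subgroup. It is defined over $\Zp$, and $M$ commutes with all the cocharacters $\sigma^i(\mu)$. Let $\chi$ be the sum of the roots of $N$. This is a $\sigma$-invariant dominant weight, and $P$ is the stabiliser of the line through $v_\chi$. The \textit{$\mu$-ordinary locus} $U\subseteq X_k$ is the open set where $\varphi$ is not nilpotent on the fibre of the bundle associated with $V_\chi$.
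\end{defi}

\begin{lemm}\label{normal:l}
Let $A$ be a test ring over $U$ with an adapted frame. There is a unique rank one direct summand $L\subseteq V_\chi\otimes A$ which is generated by $\varphi(L)$. It is horizontal, and Zariski locally it is spanned by $qv_\chi$ for some $q\in\tilde Q(A)$.
\end{lemm}
\begin{proof}
Let $r$ be the order of $\sigma$ on $\Delta$, and lift $g$ étale locally to $\tilde G$. If $\alpha\notin\Delta_M$, then one of the spaces $V^0_{\sigma^i\alpha}$ is a line, so $\varphi^r$ has rank at most one on $V_\alpha\otimes A/p$. The same holds on $V_\chi$, which is a summand of a tensor product of such $V_\alpha$.

Near a given point, choose $w\in G(W)v_\chi$ which is not killed by $\varphi^r$ at that point. By the rank bound and non-nilpotence, the vectors $\varphi^{j}(w)$ span direct summands, and these converge $p$-adically to the unique line $L$ of the statement. They lie in $G/P\subseteq\mathbb P(V_\chi)$, since this is true after inverting $p$. Hence so does $L$. The map $L\to (V_\chi\otimes A/L)\otimes\Omega^1$ induced by $\nabla$ commutes with Frobenius, which is divisible by $p$ on $\Omega^1$. It is therefore zero.

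Every $Q$-orbit in $G/P$ contains an extremal weight line. Such a line lies in $V^0_\chi$ only if it is conjugate to the line through $v_\chi$ under the Levi subgroup of $Q$. Since $\pi(L)$ vanishes nowhere, $L$ lies in the orbit $QP/P$. This orbit is covered by $Q$-translates of the big cell, so $\tilde Q\to QP/P$ has local sections.
\end{proof}

\begin{cons}\label{rho:c}
An adapted frame is \textit{normal} if $L$ is spanned by $v_\chi$. In a normal frame $g$ lies in $P(A)$ and $\Theta$ takes values in $\Lie(P)$. Let $m\in M(A)$ be the image of $g$. Two normal frames differ by some $q\in (Q\cap P)(A)$, and if $q_M$ is its image in $M(A)$, then $m$ changes to $q_M^{-1}m\,\sigma(q_M)$. By Lang's theorem, the solutions of $u^{-1}m\,\sigma(u)=1$ in $M$ form a pro-étale $M(\Zp)$-torsor over $U$. Provided that $U$ is not empty, we get the \textit{Igusa representation}
$$\rho\colon\pi_1(U)\to M(\Zp),$$
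whose image we denote by $\Gamma_v$.

Since $L$ is horizontal, it defines a crystal in $P$-torsors, hence one in $M$-torsors. The elements $m$ describe the Frobenius structure which $\varphi$ induces on the latter. Thus $\rho$ does not depend on the Frobenius lifts, and its formation commutes with pullback to $C$.
\end{cons}

\section{Heights of horizontal subspaces}\label{sec:heights}
A connection in characteristic $p$ has many more horizontal subspaces than in characteristic $0$. We show here that the new ones have large height (Lemma \ref{bounded:l}), and we record how heights behave under $\nabla$ and $\varphi$. The zero estimates of Lemma \ref{zero:l}, which are of the classical Wronskian type, imply that $U$ is not empty.

\subsection{} Fix, in characteristic $0$, a dense open $C^\circ\subseteq C$ with an adapted frame and an étale coordinate $t$. Put $\partial=d/dt$ and $F=k(C)$. For a representation $\sV$ of $\tilde G$, we write $\nabla=\partial+\theta$ for the resulting operator on $\sV\otimes E(C)$ or $\sV\otimes F$. A subspace is \textit{horizontal} if it is stable under $\nabla$.

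In characteristic $0$, the differential Galois group of $\partial+\theta$ is a subgroup of $\tilde G$ which maps onto $G$, so it is $\tilde G$. Consequently, over any algebraically closed field of characteristic $0$, \textit{the horizontal subspaces are exactly those spanned by subrepresentations of $\sV$}.

\begin{lemm}\label{zero:l}
Fix a representation $\sV$ of $\tilde G$, of dimension $r$.
\begin{itemize}
\item[(i)] Suppose that $\sV$ is irreducible and fix $0\neq\omega\in\sV^\vee\otimes E(C)$. For $p$ large, $\omega,\nabla\omega,\dots,\nabla^{r-1}\omega$ form a basis of $\sV^\vee\otimes F$. In particular, $\omega$ vanishes on no nonzero horizontal subspace of $\sV\otimes F$.
\item[(ii)] Fix $\omega\in\sV^\vee$. After shrinking $C^\circ$, the following holds for $p$ large at every $x\in C^\circ(k)$, with $t$ translated so as to vanish at $x$. Let $g\in\tilde G(k[[t]])$ satisfy $\nabla g\equiv0 \bmod t^{p-1}$ and let $w\in\sV_k$. If the function $\gamma\mapsto\omega(\gamma w)$ on $\tilde G_k$ is not zero, then $\mathrm{ord}_t\,\omega(gw)<r$.
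\end{itemize}
\end{lemm}
\begin{proof}
In characteristic $0$, the forms $\nabla^j\omega$ with $j<r$ span the smallest horizontal subspace containing $\omega$. In (i) this is the whole space, and we reduce a nonzero determinant modulo $p$.

In (ii) it is spanned by the subrepresentation $\sE\subseteq\sV^\vee$ generated by $\omega$. After shrinking $C^\circ$, the $\nabla^j\omega$ generate $\sE\otimes\calO_{C^\circ}$, and this remains true modulo $p$. For $j<r$, the functions $\partial^j(\omega(gw))$ and $(\nabla^j\omega)(gw)$ agree at $x$. If they all vanish there, then $\sE$ kills $g(0)w$, and hence the whole orbit of $w$.
\end{proof}

\begin{prop}\label{generic:p}
The generic point of $C_k$ maps to $U$. In particular, $U$ is dense in $X_k$.
\end{prop}
\begin{proof}
Let $e\in V_\chi\otimes F$ be a nonzero horizontal vector, such as $\varphi(v_\chi)$. Lemma \ref{zero:l}(i) gives $\omega_\chi(e)\neq0$, so $\pi(e)\neq0$. By Lemma \ref{horizontal:l}, $\varphi(e)$ is again a nonzero horizontal vector. Thus $\varphi$ is not nilpotent.
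\end{proof}

\begin{defi}
The \textit{height} $\hgt(\calF)\geq0$ of a subspace $\calF\subseteq\sV\otimes F$ is minus the degree of the subbundle of $\sV\otimes\calO_{\bar C_k}$ that it defines.
\end{defi}

\begin{lemm}\label{bounded:l}
Fix $\sV$ and a number $c$. For $p$ large, every horizontal subspace of $\sV\otimes F$ of height at most $c$ is equal to $\sE\otimes F$ for a subrepresentation $\sE\subseteq\sV_k$.
\end{lemm}
\begin{proof}
The morphisms of degree at most $c$ from $\bar C$ to the Grassmannians of $\sV$ form a scheme of finite type over our ring of $S$-integers. Those which are horizontal but do not come from a subrepresentation form a constructible subset. It has no point of characteristic $0$, so it lies over finitely many primes.
\end{proof}

\begin{lemm}\label{heights:l}
Fix $\sV$ and let $\calF,\calF'\subseteq\sV\otimes F$ be subspaces.
\begin{itemize}
\item[(i)] We have $\hgt(\calF\cap\calF')\leq\hgt(\calF)+\hgt(\calF')$.
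\item[(ii)] The largest horizontal subspace of $\calF$ has height $O(\hgt(\calF)+1)$.
\item[(iii)] Suppose that $\sV$ is the sum of the $V_\lambda$ over a $\sigma$-stable family of weights in the root lattice. If $\calF$ is horizontal, then $\hgt(\varphi^{-1}\calF)\leq\hgt(\calF)/p+O(1)$.
\end{itemize}
\end{lemm}
\begin{proof}
We identify subspaces with subbundles. The bundle $\mathcal Q=(\sV\otimes\calO)/\calF$ is globally generated, so all its subsheaves have degree at most $\hgt(\calF)$. Therefore, for an effective divisor $Z$, the kernel of any morphism $\calF'\to\mathcal Q(Z)$ has height at most
$$\hgt(\calF')+\hgt(\calF)+\dim\sV\cdot\deg Z.$$
Taking $Z=0$ gives (i). For (ii), we apply this to the map $\calF\to\mathcal Q(Z)$ induced by $\nabla$, where $Z$ is fixed, and iterate at most $\dim\sV$ times.

For (iii), recall that $\varphi$ is regular on all of $\bar C_k$ for the canonical extensions. In our frame, its linearisation is thus a morphism $\sV^{(p)}\otimes\calO\to\sV\otimes\calO(pZ)$ with $Z$ fixed. The inverse image of $\calF$ under this morphism has height at most $\hgt(\calF)+O(p)$. By Lemma \ref{horizontal:l}, it is stable under the trivial connection. By Cartier descent it is the Frobenius pullback of $\varphi^{-1}\calF$, so its height is $p\cdot\hgt(\varphi^{-1}\calF)$.
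\end{proof}

\section{The \texorpdfstring{$\dagger$}{dagger}-hull modulo \texorpdfstring{$p$}{p}}\label{sec:hull}
The theorem on $\dagger$-hulls \cite[Thm. 4.1.3]{DA23} implies that every subobject of the minimal slope part of an overconvergent $F$-isocrystal is cut out by an overconvergent subobject. Theorem \ref{hull:t} is the corresponding statement modulo $p$. Together with Nori's theory, it accounts for the derived group of $M$.

\spa

Choose $q\in\tilde Q(F)$ which carries our fixed frame to a normal one. Let $\Gamma\subseteq M(\Zp)$ be the image of $\Gal(F^\sep/F)$ under $\rho$, and let $\tilde\Gamma\subseteq\tilde M(\Zp)$ be its inverse image. Up to conjugation, $\Gamma\subseteq\Gamma_v$. If $\sV$ is as in Lemma \ref{heights:l}(iii), then $\sV^N$ is the sum of the irreducible representations of $M$ with the same highest weights, and it lies in degree $0$. We put $\calU\coloneqq q(\sV^N\otimes F)$. In the normal frame, $\varphi$ acts on $\calU$ as $m\circ\sigma$. Hence $\calU$ is the étale $\varphi$-module attached to the action of $\Gamma$ on $\sV^N(\Fp)$.

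\begin{theo}\label{hull:t}
Fix $\sV$ as above. For $p$ large, every $\varphi$-stable subspace $\calF\subseteq\calU$ is equal to $(\sE\otimes F)\cap\calU$ for a subrepresentation $\sE\subseteq\sV_k$ of $G$.
\end{theo}
\begin{proof}
Consider the increasing union $\calF^\infty=\bigcup_j\varphi^{-j}(\calF)\subseteq\sV\otimes F$, and let $\calF^\dagger$ be its largest horizontal subspace. Since $\calU$ is étale, $\calF$ is spanned by $\varphi(\calF)$ and $\varphi$ is injective on $\calU/\calF$. The first fact shows that $\calF$ is horizontal, and the second that $\calF^\infty\cap\calU=\calF$. Thus $\calF^\dagger\cap\calU=\calF$.

The span of $\varphi(\calF^\dagger)$ is a horizontal subspace of $\calF^\infty$, so it is contained in $\calF^\dagger$. We get
$$\calF^\dagger\subseteq\varphi^{-1}(\calF^\dagger)\subseteq\calF^\infty,$$
and $\calF^\dagger$ is also the largest horizontal subspace of $\varphi^{-1}(\calF^\dagger)$. By Lemma \ref{heights:l}, there is a constant $c$ such that
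$$\hgt(\calF^\dagger)\leq c\,\big(\hgt(\calF^\dagger)/p+1\big).$$
For $p\geq 2c$ this gives $\hgt(\calF^\dagger)\leq2c$, and Lemma \ref{bounded:l} applies.
\end{proof}

\begin{coro}\label{stable:c}
Let $\sR$ be a representation of $M^\ad$ over $\Fp$ whose dimension and weights are bounded independently of $p$. For $p$ large, every $\Gamma$-stable subspace of $\sR$ is stable under the algebraic group $M$.
\end{coro}
\begin{proof}
For a suitable bounded integer $a$, the highest weights of $\sR\otimes\chi^a$ are dominant for $G$. They form a $\sigma$-stable family in the root lattice, so $\sR\otimes\chi^a\simeq\sV^N(\Fp)$ for one of finitely many $\sV$. The twist does not affect stable subspaces.

Choose $u\in M(F^\sep)$ with $u^{-1}m\,\sigma(u)=1$. If $\sR'$ is $\Gamma$-stable, then $qu(\sR'\otimes F^\sep)$ descends to a $\varphi$-stable subspace of $\calU$. Let $\sE$ be as in Theorem \ref{hull:t}. Since $qu$ preserves $\sE\otimes F^\sep$, we find $\sR'\otimes k=\sE\cap\sV^N$, which is stable under $M$.
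\end{proof}

\begin{prop}\label{derived:p}
The group $\tilde\Gamma$ contains $\tilde M^\der(\Zp)$.
\end{prop}
\begin{proof}
Let $\bar\Gamma$ be the image of $\Gamma$ in $M^\ad(\Fp)$. The logarithms of its elements of order $p$ span a $\Gamma$-stable subspace of $\Lie(M^\ad_{\Fp})$. By Corollary \ref{stable:c}, this subspace is $\Lie(M_1)$ for a decomposition $M^\ad_{\Fp}=M_1\times M_2$. Every element of $p$-power order of $\bar\Gamma$ then lies in $M_1$, so the image $\Gamma_2$ of $\bar\Gamma$ in $M_2(\Fp)$ has order prime to $p$.

By Jordan's theorem, $\Gamma_2$ has an abelian normal subgroup of index at most some $J=O(1)$. Its span in $\End(\Lie(M_2))$ is a commutative étale algebra, and it is stable under $M_2$ by Corollary \ref{stable:c}. As $M_2$ is connected, it centralises this algebra. As it is adjoint, the abelian subgroup is trivial and $|\Gamma_2|\leq J$.

Suppose that $M_2\neq1$, and consider its irreducible representation whose highest weight is $J$ times the sum of the positive roots. It is defined over $\Fp$ and has dimension greater than $J$. The $\Gamma_2$-orbit of a nonzero vector spans a proper subspace, contradicting Corollary \ref{stable:c}. Hence $M_2=1$.

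\spa

The one-parameter subgroups through the elements of order $p$ of $\bar\Gamma$ therefore generate $M^\ad$. By \cite[Thm. B]{Nor87}, $\bar\Gamma$ contains the subgroup of $M^\ad(\Fp)$ generated by unipotent elements. This is the image of $\tilde M^\der(\Fp)$, because $\tilde M^\der$ is simply connected.

The commutator map of $\tilde M$ factors through $M^\ad\times M^\ad\to\tilde M^\der$, and it sends $\Gamma\times\Gamma$ into $\tilde\Gamma$. Since $\tilde M^\der(\Fp)$ is perfect, the closed subgroup $\tilde\Gamma\cap\tilde M^\der(\Zp)$ maps onto it. For $p$ large, no proper closed subgroup of $\tilde M^\der(\Zp)$ has this property \cite[Thm. 1.3]{Vas03}.
\end{proof}

\section{Local monodromy}\label{sec:local}
To complete the computation of $\Gamma_v$ we have to treat the torus $\tilde M/\tilde M^\der$. We first find points where one Hasse invariant has a simple zero and enough of the others do not vanish (Proposition \ref{point:p}). We then compute the image of inertia at these points (Proposition \ref{inertia:p}).

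\subsection{} For $\alpha\in\Delta\setminus\Delta_M$, let $L_\alpha\subseteq V_\alpha\otimes F$ be the line through $qv_\alpha$ and put $d_\alpha=\hgt(L_\alpha)$. Over $F^\sep$, where $g$ lifts to $\tilde G$, this line is spanned by $\varphi(L_{\sigma^{-1}\alpha})$. So it is horizontal with zero $p$-curvature, and it has a horizontal generator $e_\alpha$ over $F$. By Lemma \ref{bounded:l}, $d_\alpha$ tends to infinity with $p$.

The order of a horizontal vector at a point $x\in C^\circ(k)$ is divisible by $p$. When working at $x$, we always multiply $e_\alpha$ by a $p$-th power so that it is regular and nonzero there. With this convention, we call $h_\alpha\coloneqq\omega_\alpha(e_\alpha)$ the \textit{Hasse invariant} of $\alpha$. It is nonzero by Lemma \ref{zero:l}(i).

\begin{prop}\label{point:p}
Let $\Omega$ be a $\sigma$-orbit in $\Delta\setminus\Delta_M$ and choose $\beta\in\Omega$ with $d_\beta$ maximal. There is a point $x\in C^\circ(k)$ with the following properties.
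\begin{itemize}
\item[(i)] The function $h_\beta$ has a simple zero at $x$.
\item[(ii)] The vector $\pi(e_\beta)/h_\beta$ is regular at $x$.
\item[(iii)] We have $h_\alpha(x)\neq0$ for every $\alpha\in\Delta\setminus\Delta_M$ such that $\alpha\neq\beta$ and $d_\alpha\leq d_\beta$.
\end{itemize}
\end{prop}
\begin{proof}
Put $r=\dim V_\beta$ and let $w_0,\dots,w_{r-1}$ be the basis dual to the $\nabla^j\omega_\beta$. Then
$$e_\beta/h_\beta=\sum_j(\partial^jh_\beta/h_\beta)\,w_j.$$
The right-hand side has poles of bounded order at a fixed finite set of points, poles of order less than $r$ at the remaining zeros of $h_\beta$, and no other poles. Hence $h_\beta$ has at least $d_\beta/r-O(1)$ distinct zeros in $C^\circ$. We show that only $o(d_\beta)$ of them fail one of the conditions.

The number of points where (ii) fails is at most $\hgt(\pi L_\beta)$. Choose $a\geq1$ such that $\lambda=a\varpi_\beta$ lies in the root lattice. Inside $V_\lambda\otimes F$ we have
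$$(\pi L_\beta)^{\otimes a}=\varphi^{-1}(L_{\sigma\beta}^{\otimes a})\cap (V^0_\lambda\otimes F).$$
By Lemma \ref{heights:l} and the choice of $\beta$, we get $\hgt(\pi L_\beta)\leq d_\beta/p+O(1)$.

\spa

For (i) and (iii) we construct auxiliary polynomials over $E(C)$. In the first case, put $\lambda=\varpi_\beta$ and $\omega'=\nabla\omega_\beta$. In the second, put $\lambda=\varpi_\alpha+\varpi_\beta$ and $\omega'=\omega_\alpha$. Consider the flag variety in $\mathbb P(V_\lambda)$, of dimension $\delta$, and its homogeneous coordinate ring $\bigoplus_bA_b$, where $A_b=V^\vee_{b\lambda}\otimes E(C)$. The section $\omega_\beta$ cuts out an integral Schubert divisor. The section $\omega'$ does not vanish on it: in the first case it is not proportional to $\omega_\beta$, and in the second it defines another Schubert divisor.

Let $J_b\subseteq A_b$ be the subspace spanned by the multiples of $\omega_\beta$ and $\omega'$. The dimension of $A_b$ grows like $b^\delta$, while $\dim A_b/J_b=O(b^{\delta-2})$ by the Koszul complex. For every $s$, the conditions
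$$\nabla^jR\in J_b\qquad(0\leq j<s)$$
define an $E(C)$-subspace of $A_b$ of codimension at most $s\dim A_b/J_b$. Given $\varepsilon>0$, we can therefore fix $b$, an integer $s\geq b/\varepsilon$, and a nonzero $R\in A_b$ which satisfies them.

Now reduce modulo a large $p$. Let $e\in V_{b\lambda}\otimes F$ be the horizontal vector $e_\beta^{\otimes b}$ in the first case and $(e_\alpha\otimes e_\beta)^{\otimes b}$ in the second. By Lemma \ref{zero:l}(i) we have $R(e)\neq0$. The line through $e$ has height at most $2bd_\beta$, so $R(e)$ has at most $2bd_\beta+O_\varepsilon(1)$ zeros, counted with multiplicity. On the other hand, $\partial^j(R(e))=(\nabla^jR)(e)$. Outside a fixed finite set, $R(e)$ thus vanishes to order at least $s$ at each common zero of $h_\beta$ and $\partial h_\beta$ in the first case, and of $h_\beta$ and $h_\alpha$ in the second. There are at most $2\varepsilon d_\beta+O_\varepsilon(1)$ such points. It remains to take $\varepsilon$ small and then $p$ large.
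\end{proof}

\subsection{} The weights $\varpi_\alpha$ with $\alpha\notin\Delta_M$ form a basis of the character group of $\tilde M$. They give an exact sequence
\begin{equation}\label{torus:eq}
1\to\tilde M^\der(\Zp)\to\tilde M(\Zp)\to\prod_\Omega W(\F_\Omega)^\times,
\end{equation}
where $\Omega$ runs over the $\sigma$-orbits in $\Delta\setminus\Delta_M$ and $\F_\Omega$ is the field with $p^{|\Omega|}$ elements.

Let $x\in C^\circ(k)$. Translate $t$ so that it vanishes at a lift of $x$, put $\sigma(t)=t^p$, and let $A$ be the $p$-adic completion of $W((t))$. Since $W[[t]]$ is strictly henselian, we can lift $g$ to $\tilde G(W[[t]])$. By Lemma \ref{normal:l}, Construction \ref{rho:c} can then be carried out in $\tilde G$ over $A$. It yields a lift
$$\tilde\rho_x\colon\Gal\big(k((t))^\sep/k((t))\big)\to\tilde M(\Zp)$$
of the local restriction of $\rho$. We write $\rho_{x,\Omega}$ for its component in $W(\F_\Omega)^\times$.

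\begin{prop}\label{inertia:p}
Let $\Omega$, $\beta$, and $x$ be as in Proposition \ref{point:p}. Then $\rho_{x,\Omega}$ is surjective. If $\Omega'\neq\Omega$ is an orbit such that $d_\alpha\leq d_\beta$ for all $\alpha\in\Omega'$, then $\rho_{x,\Omega'}$ is trivial.
\end{prop}
\begin{proof}
In this proof $L_\alpha\subseteq V_\alpha\otimes A$ is the line defined by a normal frame over $A$, and a bar denotes reduction modulo $p$. Let $\xi_\alpha$ be the generator of $p^\mu L_\alpha$ with $\omega_\alpha(\xi_\alpha)=1$, and put
$$y_\alpha=\sigma(\xi_{\sigma^{-1}\alpha}),\qquad u_\alpha=\omega_\alpha(gy_\alpha).$$
The vector $gy_\alpha$ generates $L_\alpha$, so $\xi_\alpha=p^\mu(gy_\alpha)/u_\alpha$. In the basis $gy_\alpha/u_\alpha$, the map $\varphi\colon L_{\sigma^{-1}\alpha}\to L_\alpha$ has matrix $u_\alpha$. The character attached to an orbit is thus the Galois action on the invertible solutions of
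\begin{equation}\label{system:eq}
w_\alpha=u_\alpha\,\sigma(w_{\sigma^{-1}\alpha}),
\end{equation}
where $\alpha$ runs over the orbit.

For $\alpha\in\Omega\cup\Omega'$, the vector $\bar\xi_\alpha=\pi(e_\alpha)/h_\alpha$ is regular at $x$. Hence $\bar g\bar y_\alpha$ is a horizontal generator of $\bar L_\alpha$ which is regular and nonzero at $x$, and $\bar u_\alpha$ is a unit times $h_\alpha$.

On $\Omega'$ all the $\bar u_\alpha$ are units at $x$. The iteration in the proof of Lemma \ref{normal:l} then converges over $W[[t]]$, so the $L_\alpha$ are defined over this ring and $u_\alpha\in W[[t]]^\times$. In this case \eqref{system:eq} has an invertible solution in $W[[t]]$, and $\rho_{x,\Omega'}$ is trivial.

\spa

We turn to $\Omega$. As $p$ is odd, it suffices to prove surjectivity modulo $p^2$. Modulo $p$, the system says that $\bar w_\beta^{\,1-|\F_\Omega|}$ is a uniformiser. So $\rho_{x,\Omega}$ maps onto $\F_\Omega^\times$.

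Modulo $p^2$, write $\xi_\alpha=\xi'_\alpha+p\zeta_\alpha$, where $\xi'_\alpha$ has coefficients in $W[[t]]$, $\zeta_\alpha\in V_\alpha\otimes k((t))$, and $\omega_\alpha(\zeta_\alpha)=0$. Let $\kappa$ be the largest pole order of the $\zeta_\alpha$ for $\alpha\in\Omega$. We claim that $\kappa\geq1$. Write $e^0$ and $e^1$ for the components of $\bar g\bar y_\beta$ of degrees $0$ and $1$. Horizontality gives
$$\partial e^0+\theta_0e^0+\theta_{-1}e^1=0.$$
Since $e^0=\bar u_\beta\bar\xi_\beta$ vanishes to order exactly one at $x$, we have $e^1(x)\neq0$. The degree $1$ component of $\zeta_\beta$ is $e^1/\bar u_\beta$ up to a regular vector, which proves the claim.

For $\alpha\in\Omega$, define $y_\alpha^\circ,z_\alpha^\circ\in V_\alpha\otimes k$ by
$$\bar y_\alpha\equiv y^\circ_\alpha\quad\text{and}\quad t^{p\kappa}\sigma(\zeta_{\sigma^{-1}\alpha})\equiv z_\alpha^\circ\pmod{t^p}.$$
The vector $y^\circ_\alpha$ lies in the orbit of $v_\alpha$, we have $\omega_\alpha(y^\circ_\alpha)=1$ and $\omega_\alpha(z_\alpha^\circ)=0$, and not all $z^\circ_\alpha$ vanish. Modulo $p^2$, we can write $u_\alpha=u'_\alpha(1+pa_\alpha)$, where $u'_\beta\in tW[[t]]^\times$, $u'_\alpha\in W[[t]]^\times$ for $\alpha\neq\beta$, and
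\begin{equation}\label{a:eq}
t^{p\kappa}a_\alpha\equiv\frac{\omega_\alpha(\bar gz^\circ_\alpha)}{\omega_\alpha(\bar gy^\circ_\alpha)}\pmod{t^{p-2}}.
\end{equation}
The factors $u'_\alpha$ contribute a character of order prime to $p$. The factors $1+pa_\alpha$ contribute the additive character, with values in $\F_\Omega$, of the system $b_\alpha=a_\alpha+b_{\sigma^{-1}\alpha}^p$.

Suppose that this additive character is not surjective. Its image is then killed by $z\mapsto\mathrm{Tr}_{\F_\Omega/\Fp}(cz)$ for some $c\in\F_\Omega^\times$. Put $c_{\sigma^i\beta}=c^{p^i}$. The element $b=\sum c_\alpha b_\alpha$ lies in $k((t))$ and satisfies
$$b-b^p=a\coloneqq\sum c_\alpha a_\alpha.$$
As $a$ has a pole of order at most $p\kappa+1$, the pole of $b$ has order at most $\kappa$. Therefore $\partial a=\partial b$ has a pole of order at most $\kappa+1$.

\spa

To obtain a contradiction, consider the rational function
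$$\Psi(\gamma)=\sum_{\alpha\in\Omega}c_\alpha\frac{\omega_\alpha(\gamma z^\circ_\alpha)}{\omega_\alpha(\gamma y^\circ_\alpha)}$$
on $\tilde G_k$. Its denominators are translates of the equations of the Bruhat divisors. They are pairwise non-associate prime elements of the factorial ring $k[\tilde G]$. If $\Psi$ were constant, each fraction would be regular. Being invariant under left translation by $\tilde B^-$, it would be constant, and evaluation at $1$ would show that it is zero. This forces all the $z^\circ_\alpha$ to vanish, so $\Psi$ is not constant.

Let $c_0$ be the constant coefficient of the Laurent series $\Psi(\bar g)$. After clearing denominators, $\Psi-c_0$ becomes a nonzero matrix coefficient of $\bigotimes_{\alpha\in\Omega} V_\alpha$ for the fixed linear form $\bigotimes\omega_\alpha$. By Lemmas \ref{horizontal:l} and \ref{zero:l}(ii), the order $j$ of $\Psi(\bar g)-c_0$ is bounded independently of $p$. It is nonzero by the choice of $c_0$. By \eqref{a:eq}, $\partial a$ has a pole of order exactly $p\kappa-j+1$, which exceeds $\kappa+1$ for $p$ large.
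\end{proof}

\begin{theo}\label{Igusa:t}
For $p$ large, $M(\Zp)^+\subseteq\Gamma_v\subseteq M(\Zp)$.
\end{theo}
\begin{proof}
Order the orbits $\Omega$ by increasing value of $\max_{\alpha\in\Omega}d_\alpha$, breaking ties arbitrarily. By Proposition \ref{inertia:p}, for each $\Omega$ the image of $\tilde\Gamma$ in the product in \eqref{torus:eq} has a subgroup which maps onto the factor $\Omega$ and is trivial on the preceding factors. Hence $\tilde\Gamma$ maps onto the product. By Proposition \ref{derived:p}, we get $\tilde\Gamma=\tilde M(\Zp)$.
\end{proof}

\section{Main theorem}\label{sec:main}
In this last section we return to the local system $\Lambda_p\coloneqq\Lambda\otimes\Zp$. We construct $\bP$ and identify the image of $D_v$ in its Levi quotient with $\Gamma_v$ (Lemma \ref{Levi:l}). Theorem \ref{Igusa:t} then leaves only finitely many ways for $I_v$ to be smaller than $\bN(\Zp)$, and each of them would produce a horizontal subspace excluded by Lemma \ref{zero:l}. We use Faltings' functor in its covariant form.

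\begin{theo}[{\cite[\S II and Thm. 6.2]{Fal89}}]\label{Faltings:t}
Let $R$ be the $p$-adic completion of a small smooth $W$-algebra with connected special fibre. There is an exact fully faithful functor $\TT$ from Fontaine--Laffaille modules over $R$, possibly with $p$-torsion and with weights in a fixed interval of length $p-2$, to representations of $\pi_1(R[\tfrac1p])$. It preserves ranks, and it commutes with pullback and with tensor operations within this range. If $\mathrm{Spf}(R)$ is open in the completion of $X_W$ and $p$ is large, then $\TT(H)=\Lambda_p$.
\end{theo}

We take $\mathrm{Spf}(R)$ inside the $\mu$-ordinary locus. Let $\calK$ be the completion of $K(X)$ at the generic point of $X_k$. The groups $D_v$ and $I_v$ are the images of the absolute Galois groups of $\calK\bar K$ and $\calK^{\mathrm{ur}}\bar K$, and these act through $\pi_1(R[\tfrac1p])$.

\begin{lemm}\label{Levi:l}
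There are a parabolic subgroup $\bP=\bM\bN$ of $\bG_{\Zp}$ and an isomorphism $\iota\colon M\to\bM$ with the following properties.
\begin{itemize}
\item[(i)] We have $D_v\subseteq\bP(\Zp)$ and $I_v\subseteq\bN(\Zp)$, and the image of $D_v$ in $\bM(\Zp)$ is $\iota(\Gamma_v)$.
\item[(ii)] The map $\iota$ identifies the roots of $G$ and $N$ with those of $\bG$ and $\bN$. In particular, it lifts to an isomorphism $\tilde M\to\tilde\bM$.
\end{itemize}
\end{lemm}
\begin{proof}
Choose a cocharacter of $T$ over $\Zp$ which defines $P$ and has centraliser $M$. It gives a $P$-stable filtration of $V_0$. Using normal frames, we obtain a filtration of $H_R$ by Fontaine--Laffaille submodules, and hence a filtration of $\Lambda_p$ stable under $\pi_1(R[\tfrac1p])$.

At a point of $\mathrm{Spf}(R)(W)$, the comparison isomorphism over $B_{\mathrm{dR}}$ identifies $G$ with $\bG$. Indeed, by the global invariant cycle theorem \cite{Del71}, the invariant tensors on both sides are obtained by restriction from smooth compactifications of the fibre powers of $Y$ over $X$, and the comparison is functorial. In particular, $\TT$ sends the submodule of $\End(H)$ defined by $\mathfrak g$ to $\Lie(\bG_{\Zp})$. The comparison also respects the filtrations just constructed. Thus the stabiliser of the filtration in $\bG_{\Q_p}$ is parabolic. It extends to a parabolic subgroup $\bP=\bM\bN$ of $\bG_{\Zp}$, and the filtration is split by a central cocharacter of $\bM$. So $\bM$ is a closed subgroup of $\GL(\gr\Lambda_p)$.

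\spa

Let $\underline V$ be the Fontaine--Laffaille module $(V_W,\mathrm{Fil},\sigma\mu(p))$ over $W$. In a normal frame with $m=1$, equation \eqref{horizontal:eq} shows that the $\Lie(M)$-component of $\Theta$ is fixed by $\sigma^*$, hence zero. Thus $\gr H$ is the twist of $\underline V\otimes R$ by $\rho$. It follows that $\gr\Lambda_p=\TT(\underline V)$, that $I_v$ acts trivially on it, and that $D_v$ acts through $\Gamma_v$.

Let $\mathcal A\subseteq\End(V_0)$ be the subalgebra of elements which commute with $\mu$. It acts on $\underline V$, and its group scheme of units contains $M$. By faithfulness, $\mathcal A\to\End(\TT(\underline V))$ is injective modulo $p$. We obtain a closed immersion $\iota\colon M\to\GL(\gr\Lambda_p)$. The Lie algebra of its image is
$$\TT(\gr^0\mathfrak g)=\gr^0\Lie(\bG_{\Zp})=\Lie(\bM).$$
Both groups are flat with connected generic fibre, so $\iota(M)=\bM$. This proves (i). For (ii), note that $\TT$ preserves the ranks of the $T$-isotypic summands of $\gr\,\mathfrak g$, and that the roots determine the coroots and hence the simply connected cover.
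\end{proof}

\begin{theo}\label{main:t}
For $p$ large, $\bP(\Zp)^+\subseteq D_v\subseteq\bP(\Zp)$ and $I_v=\bN(\Zp)$.
\end{theo}
\begin{proof}
By Lemma \ref{Levi:l} and Theorem \ref{Igusa:t}, the image of $D_v$ in $\bM(\Zp)$ contains $\bM(\Zp)^+$. It remains to prove that $I_v=\bN(\Zp)$. For this it suffices that $I_v$ map onto the Frattini quotient of $\bN(\Zp)$, which for $p$ large is $\bN^{\mathrm{ab}}(\Fp)$.

Put $\mathfrak n=\Lie(N)$. Over $k$ we have $\mathfrak n/[\mathfrak n,\mathfrak n]=\bigoplus_{\alpha\notin\Delta_M}\mathfrak n_\alpha$, where $\mathfrak n_\alpha$ is the sum of the root spaces for the roots congruent to $\alpha$ modulo $\Z\Delta_M$. These are irreducible representations of $M$ with distinct central characters \cite{ABS90}. For $p$ large, they remain irreducible and pairwise non-isomorphic under $\tilde M(\Fp)$. The same description applies to $\bN$ through $\iota$. As $I_v$ is normal in $D_v$, its image in $\bN^{\mathrm{ab}}(\Fp)$ is stable under $\tilde\bM(\Fp)$. It is therefore the sum of the factors indexed by some set of $\sigma$-orbits.

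Suppose that an orbit $\Omega$ is missing. Let $\mathfrak n'$ be the kernel of $\mathfrak n\to\bigoplus_{\alpha\in\Omega}\mathfrak n_\alpha$. Using normal frames, $\Lie(P)/\mathfrak n'$ defines a Fontaine--Laffaille module $\calE$ killed by $p$, which is a subquotient of $\End(H)$. By assumption, $I_v$ acts trivially on $\TT(\calE)$.

\spa

We claim that the Hodge filtration of $\calE$ is horizontal. There is a finite unramified extension $\calK'/\calK$ whose absolute Galois group acts on $\TT(\calE)$ through $\Gal(\bar K/K)$. Spread it out to a $p$-complete étale $R$-algebra $R'$. Given a finite Galois cover of $R'[\tfrac1p]$, we can make the components of the special fibre of its normalisation disjoint by localising $R'$. After completion, the cover splits accordingly, and its monodromy group becomes the decomposition group at $p$. We may thus assume that all of $\pi_1(R'[\tfrac1p])$ acts on $\TT(\calE)$ through $\Gal(\bar K/K)$. If $y$ is a $W$-point of $R'$, the modules $\calE\otimes_RR'$ and $\calE_y\otimes_WR'$ then have isomorphic images under $\TT$. By full faithfulness they are isomorphic. This proves the claim over a dense open subset of $U$, and hence over $U$.

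We now pull back to the generic point of $C_k$, using Proposition \ref{generic:p}, and work in a normal frame. Choose $\alpha\in\Omega$ with $\ell(\alpha)>0$. The subspace $\mathrm{Fil}^0\calE$ contains $\Lie(T)$ and has no component along $\mathfrak n_\alpha$. Since it is horizontal, it contains $[\theta,\Lie(T)]$. So the component of $\theta\in\Lie(P)\otimes F$ along $\mathfrak n_\alpha$ vanishes.

Let $V'\subseteq V_\alpha$ be the sum of the weight spaces for the weights congruent to $\varpi_\alpha-\alpha$ modulo $\Z\Delta_M$. It is nonzero, stable under $\Lie(M)$, and killed by every root space of $\mathfrak n$ outside $\mathfrak n_\alpha$. Therefore $V'\otimes F$ is horizontal. It lies in $\ker\omega_\alpha=\ker\pi$, which is the same subspace in every adapted frame. This contradicts Lemma \ref{zero:l}(i).
\end{proof}

\begin{coro}\label{covers:c}
Suppose that $\bG_\Q$ is simply connected and $p$ is large. For every $j\geq1$, the extensions of the Gauss valuation to the function field of $X(p^j)$ are indexed by $(\bG/\bP)(\Z/p^j)$. Each residue field is purely inseparable, of degree $p^{j\dim\bN}$, over a Galois extension of $k(X)$ with group $\bM(\Z/p^j)$.
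\end{coro}
\begin{proof}
By strong approximation \cite{Nor87}, the connected cover $X(p^j)\to X_{\bar K}$ has group $\bG(\Z/p^j)$. By Theorem \ref{main:t}, its decomposition and inertia groups are $\bP(\Z/p^j)$ and $\bN(\Z/p^j)$. The Gauss valuation has divisible value group and is defectless \cite{Kuh10}. Hence the order of the inertia group is the inseparable degree of the residue extension.
\end{proof}

These extensions correspond to the irreducible components of the special fibre of the normalisation, so we obtain Corollary \ref{intro-covers:c}.

\begin{exam}\label{unitary:e}
Let $f$ be a family of abelian varieties with an action of an imaginary quadratic field, of signature $(a,b)$ with $0<a<b$. Take $n=1$ and suppose that $\bG_\Q$ is the special unitary group. Jacobians of cyclic triple covers of the line provide examples \cite{AP07}. The function $\ell$ is nonzero on a single simple root.

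If $p$ splits, $\bP$ is the stabiliser in $\mathrm{SL}_{a+b}$ of a direct summand of rank $a$ or $b$. If $p$ is inert, $\sigma$ moves that root and the reduction has no ordinary fibre. In this case $D_v$ is the stabiliser of an isotropic summand of rank $a$ in the hermitian lattice $\Lambda_p$, and $D_v/I_v$ is the subgroup of $\GL_a(W(\F_{p^2}))\times\mathrm U_{b-a}(\Zp)$ which acts with determinant one on $\gr\Lambda_p$.
\end{exam}

\begin{thebibliography}{KKMS73}

\bibitem[ABS90]{ABS90} H. Azad, M. Barry, and G. Seitz, \textit{On the structure of parabolic subgroups}, Comm. Algebra \textbf{18} (1990).

\bibitem[AP07]{AP07} J. Achter and R. Pries, \textit{The integral monodromy of hyperelliptic and trielliptic curves}, Math. Ann. \textbf{338} (2007).

\bibitem[AP08]{AP08} J. Achter and R. Pries, \textit{Monodromy of the $p$-rank strata of the moduli space of curves}, Int. Math. Res. Not. (2008).

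\bibitem[CFV25]{CFV25} X. Caruso, F. Fürnsinn, and D. Vargas-Montoya, \textit{Galois groups of reductions modulo $p$ of $D$-finite series}, arXiv:2504.09429.

\bibitem[Cre92]{Cre92} R. Crew, \textit{$F$-isocrystals and their monodromy groups}, Ann. Sci. École Norm. Sup. \textbf{25} (1992).

\bibitem[D'A23]{DA23} M. D'Addezio, \textit{Parabolicity conjecture of $F$-isocrystals}, Ann. of Math. \textbf{198} (2023).

\bibitem[D'A25]{DA25} M. D'Addezio, \textit{Logarithmic Dieudonné theory and overconvergent extensions}, arXiv preprint, December 2025.

\bibitem[Del71]{Del71} P. Deligne, \textit{Théorie de Hodge, II}, Publ. Math. IHÉS \textbf{40} (1971).

\bibitem[Fal89]{Fal89} G. Faltings, \textit{Crystalline cohomology and $p$-adic Galois-representations}, in Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.

\bibitem[FC90]{FC90} G. Faltings and C.-L. Chai, \textit{Degeneration of abelian varieties}, Springer, 1990.

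\bibitem[FKW21]{FKW21} B. Farb, M. Kisin, and J. Wolfson, \textit{The essential dimension of congruence covers}, Compos. Math. \textbf{157} (2021).

\bibitem[Hid11]{Hid11} H. Hida, \textit{Irreducibility of the Igusa tower over unitary Shimura varieties}, in On certain $L$-functions, Clay Math. Proc. \textbf{13}, 2011.

\bibitem[Igu68]{Igu68} J. Igusa, \textit{On the algebraic theory of elliptic modular functions}, J. Math. Soc. Japan \textbf{20} (1968).

\bibitem[KKMS73]{KKMS73} G. Kempf, F. Knudsen, D. Mumford, and B. Saint-Donat, \textit{Toroidal embeddings I}, Lecture Notes in Math. \textbf{339}, Springer, 1973.

\bibitem[KM85]{KM85} N. Katz and B. Mazur, \textit{Arithmetic moduli of elliptic curves}, Ann. of Math. Studies \textbf{108}, 1985.

\bibitem[KS21]{KS21} A. Kret and S. W. Shin, \textit{$H^0$ of Igusa varieties via automorphic forms}, arXiv:2102.10690.

\bibitem[Kuh10]{Kuh10} F.-V. Kuhlmann, \textit{Elimination of ramification I: the generalized stability theorem}, Trans. Amer. Math. Soc. \textbf{362} (2010).

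\bibitem[LSZ19]{LSZ19} G. Lan, M. Sheng, and K. Zuo, \textit{Semistable Higgs bundles, periodic Higgs bundles and representations of algebraic fundamental groups}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem[Nor87]{Nor87} M. Nori, \textit{On subgroups of $\GL_n(\Fp)$}, Invent. Math. \textbf{88} (1987).

\bibitem[Ste69]{Ste69} S. Stepanov, \textit{The number of points of a hyperelliptic curve over a finite prime field}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{33} (1969).

\bibitem[Tsu23]{Tsu23} N. Tsuzuki, \textit{Minimal slope conjecture of $F$-isocrystals}, Invent. Math. \textbf{231} (2023).

\bibitem[Vas03]{Vas03} A. Vasiu, \textit{Surjectivity criteria for $p$-adic representations. I}, Pacific J. Math. \textbf{209} (2003).

\bibitem[vHX21]{vHX21} P. van Hoften and L. X. Xiao, \textit{Monodromy and irreducibility of Igusa varieties}, arXiv:2102.09870.

\bibitem[Wed99]{Wed99} T. Wedhorn, \textit{Ordinariness in good reductions of Shimura varieties of PEL-type}, Ann. Sci. École Norm. Sup. \textbf{32} (1999).

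\bibitem[Zhu26]{Zhu26} H. J. Zhu, \textit{Construction of generically ordinary families of hyperelliptic curves}, arXiv:2606.31783.

\end{thebibliography}

\end{document}
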